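\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem*}{Theorem}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbT{\mathbb T}
\newcommand\bbK{\mathbb K}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cZ{\mathcal Z}

\begin{document}
\title{Fuchsian groups with prescribed finite cuspidal spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inverse problem for the Maass cusp forms of a cofinite
Fuchsian group. Every finite subset of $(\frac14,\infty)$, with arbitrary
multiplicities, is shown to be the entire cuspidal spectrum of a group with
one cusp. Unwanted cusp forms are excluded by expanding to all orders in the
lengths of short geodesics and continuing these lengths to imaginary values,
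where they become cone angles.
\end{abstract}
\maketitle

\section*{Introduction}

On a non-compact hyperbolic surface of finite area the Laplacian has
continuous spectrum $[\frac14,\infty)$. An eigenvalue embedded in it belongs to
a Maass cusp form, an $L^2$ eigenfunction whose zero Fourier mode vanishes in
each cusp. Selberg showed that congruence groups have enough cusp forms to
satisfy Weyl's law. Colin de Verdi\`ere \cite{CdV1} showed that generic
perturbations of the metric destroy the embedded eigenvalues, and the work of
Phillips and Sarnak \cite{PS} led to the conjecture that the same happens within
Teichm\"uller space, unless a symmetry prevents it. Wolpert \cite{Wo}, Judge
\cite{J1} and Luo \cite{Lu} obtained results in this direction under hypotheses
on multiplicities. Hillairet and Judge \cite{HJ2} needed no such hypothesis for
the Neumann problem on a generic triangle with a cusp, whose reflection group is
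however not discrete. The survey \cite{Sa} describes the background.

We are concerned with the inverse problem of deciding which sets occur as the
cuspidal spectrum of a lattice. For variable metrics on a closed manifold of
dimension at least three, a finite initial segment of the spectrum can be
prescribed \cite{CdV2}. A lattice has only finitely many moduli, and we ask for
the whole cuspidal spectrum. Farmer and Lemurell \cite{FL} found numerically
that, for groups of genus zero with one cusp and elliptic points of order two, a
cusp form survives along a hypersurface of Teichm\"uller space. We know of no
lattice whose space of cusp forms has been shown to be finite dimensional and
non-zero. Our main result is that for groups of this same kind every finite
embedded spectrum occurs.

\begin{theorem*}
Let $\lambda_1,\dots,\lambda_k>\frac14$ be distinct and let $d_1,\dots,d_k$ be
positive integers. There is a cofinite Fuchsian group, of genus zero with one
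cusp and with all elliptic elements of order two, which has exactly $d_i$
independent Maass cusp forms of eigenvalue $\lambda_i$ for each $i$, and no other
cusp forms. The same holds for a smooth, complete, non-orientable hyperbolic
surface of finite area with one cusp.
\end{theorem*}

We do not prescribe the finitely many residual eigenvalues in $[0,\frac14)$, and
we do not obtain examples which are both smooth and orientable.

The difficulty lies in the words `no other'. The surfaces carrying the
prescribed forms make up a set of positive codimension, about which a theorem on
generic surfaces says nothing. On some such sets, for instance the surfaces with
a reflection fixing the cusp, infinitely many cusp forms are indeed forced.

The ends of our surfaces are modelled on the hyperbolic metrics
\begin{equation}\label{model}
g_b=\frac{dy^2}{y^2+b}+(y^2+b)\,d\theta^2,\qquad\theta\in\bbR/\bbZ .
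\end{equation}
This is a cusp for $b=0$, a collar around a geodesic of length $\ell$ for
$b=\ell^2$, and a cone of angle $a$ for $b=-a^2$. At the energy $\frac14+r^2$ a
short geodesic influences the rest of the surface through a formal power series
in $b$ and through the phase $r\log(1/\ell)$. We use the phases to create the
prescribed forms. If a further cusp form persisted on the resulting family, its
zero mode in the collar would vanish to all orders in $b$. By Watson's lemma it
would then survive when the geodesic is replaced by a cone point. After this
replacement the phases are free parameters, and once enough geodesics have been
replaced they absorb all the constraints. The extra form then exists on an open
set of cone surfaces, which contradicts the theorems of Hillairet and Judge on
triangles.

The ends are analysed in \S\ref{ends}, and \S\ref{global} sets up the global
problem. Eigenvalue branches are bounded under pinching in \S\ref{bounds}, and
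the passage from geodesics to cone points is carried out in \S\ref{formal}. In
\S\ref{variation} it is shown that the scattering matrices at finitely many
energies can be varied independently. The Theorem is proved in
\S\ref{prescribe}.

Following cusp forms along a pinching family goes back to Wolpert \cite{Wo}.
Expansions to all orders at a pinching neck, in which only the zero angular mode
is felt across the neck, were developed for the hyperbolic metric by Melrose and
Zhu \cite{MZ}, and we separate the modes in the same way. The interpretation of
an imaginary length as a cone angle is familiar for Weil--Petersson volumes
\cite{DN}.

\section{The model ends}\label{ends}

Consider \eqref{model} for $y\le y_0$, with $y_0$ small and $|b|\ll y_0^2$, and
put $h=y^2+b$. For $b=\ell^2$ we take $y\ge0$ and close the end by identifying
the geodesic $y=0$ with itself. The identification is either
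$\theta\sim-\theta$, which produces two elliptic points of order two, or
$\theta\sim\theta+\frac12$, which produces a M\"obius band. One choice is fixed
throughout. We call the result a \emph{cap} of length $\ell$, and write
$L=\log(1/\ell)$. The elliptic points are part of the cap and are never counted
as cone points. In a cap, the real Fourier modes which are invariant under the
identification satisfy the Neumann condition at $y=0$, and the others satisfy the
Dirichlet condition. At a cusp or cone point the non-zero modes are required to
be bounded.

Let $\mu=\frac14-\nu^2$ be near the positive real axis, so that
$|\operatorname{Re}\nu|<\frac12$. The zero mode of a solution of $\Delta v=\mu v$
satisfies $(hu')'+\mu u=0$. This has solutions
$u_\pm=y^{-1/2\pm\nu}F_\pm(b/y^2)$, with $F_\pm$ holomorphic and $F_\pm(0)=1$.
With $\beta(\nu)=\Gamma(1+\nu)/\Gamma(\frac14+\frac\nu2)^2$ set
\[
w_1=\frac{\beta(\nu)u_++\beta(-\nu)u_-}2,\qquad
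w_2=\frac{\beta(\nu)u_+-\beta(-\nu)u_-}{2\nu}.
\]
These are holomorphic in $(\mu,b)$ and real for real parameters, and
$h(w_1w_2'-w_1'w_2)=\beta(\nu)\beta(-\nu)\ne0$. If the zero mode of $v$ is
$pw_1+qw_2$ we call $(p,q)$ the \emph{datum} of $v$ at the end.

In a cap the Neumann solution is
${}_2F_1(\frac14+\frac\nu2,\frac14-\frac\nu2;\frac12;-y^2/\ell^2)$. By the
connection formula it is a multiple of
$\nu^{-1}(e^{\nu L}\beta(\nu)u_+-e^{-\nu L}\beta(-\nu)u_-)$. So the condition on
the zero mode is exactly
\begin{equation}\label{cap}
p\cosh\nu L=q\,\frac{\sinh\nu L}{\nu}.
\end{equation}
For $\mu=\frac14+r^2$ this says that the datum is a multiple of $n_r(rL)$, where
$n_r(\phi)=(r^{-1}\sin\phi,\cos\phi)$.

To describe the other modes consider, for small $\varepsilon$, the sectors
\[
\Sigma=\{0<|a|<\varepsilon,\ |\arg a|<2\pi/3\},\qquad
\Sigma'=\{0<|\ell|<\varepsilon,\ |\arg\ell|<\pi/12\}.
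\]
An \emph{admissible} function of $b$, with values in a Banach space, is a pair of
bounded holomorphic functions $f^{\rm cone}$ on $\Sigma$ and $f^{\rm cap}$ on
$\Sigma'$ such that, for some $c>0$ and wherever defined,
\[
f^{\rm cone}(a)-f^{\rm cone}(-a)=O(e^{-c/|a|}),\qquad
f^{\rm cap}(\ell)-f^{\rm cone}(i\ell)=O(e^{-c/|\ell|}).
\]
Holomorphic parameters are included by taking the Banach space to consist of
bounded holomorphic functions.

\begin{lemma}\label{watson}
The two members of an admissible function have the same asymptotic expansion
$\sum f_jb^j$, and $\partial_bf^{\rm cap}$ is bounded for small $b>0$. If all
$f_j$ vanish then $f^{\rm cone}=0$. Composition with a holomorphic map defined
near $f_0$ preserves admissibility.
\end{lemma}

\begin{proof}
The Ramis--Sibuya theorem \cite{Ba} states that bounded holomorphic functions on
sectors covering a punctured disc, with differences $O(e^{-c/|a|})$, have a
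common Gevrey expansion of order one. Applied to $f^{\rm cone}(\pm a)$ it gives
an even expansion. Watson's lemma \cite{Ba} states that such an expansion
determines the function on a sector of opening greater than $\pi$. The derivative
bound follows from Cauchy's estimates, and the last statement from the
definition.
\end{proof}

In a conformal coordinate, $g_b=V(x)(dx^2+d\theta^2)$, where $V$ is $x^{-2}$,
$a^2/\sinh^2ax$ or $\ell^2/\sin^2\ell x$. The geodesic is at $x_1=\pi/2\ell$. A
mode of frequency $\kappa\in\{2\pi,4\pi,\dots\}$ satisfies
$u''=(\kappa^2-\mu V)u$.

\begin{lemma}\label{dn}
Let $\mu$ range over a complex disc and let $x_0$ be large. For each non-zero
mode, the solution satisfying the condition at the end has
$u'(x_0)/u(x_0)=-\kappa+\psi(\mu,b)$. The function $\psi$ is admissible,
uniformly in the mode and in $\mu$, and its leading term is its value for the
cusp.
\end{lemma}

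\begin{proof}
Writing $u=e^{-\kappa x}w$ gives the Volterra equation
\[
w(x)=w_0(x)-\mu\int_x^{x_1}\frac{1-e^{-2\kappa(\xi-x)}}{2\kappa}V(\xi)w(\xi)\,d\xi .
\]
For a cap, $w_0=1\pm e^{-2\kappa(x_1-x)}$, and we integrate along the real axis
to $1/|\ell|$ and then straight to $x_1$. For a cone, $w_0=1$ and $x_1=\infty$,
and we integrate along the real axis to $1/|a|$ and then in the direction
$\exp(-\frac i2\arg a)$. On these paths $\operatorname{Re}x$ increases and
$|V|\le C|x|^{-2}$. So for large $x_0$ the equation is solved by iteration,
holomorphically in the parameters, and $\psi=w'/w$ satisfies $|\psi|\le1$ on the
real part of the path.

For the parameters $a$ and $-a$, or $\ell$ and $a=i\ell$, the potential $V$ is
the same. Both functions $\psi$ then solve $\psi'=2\kappa\psi-\psi^2-\mu V$, so
\[
(\psi_1-\psi_2)'=(2\kappa-\psi_1-\psi_2)(\psi_1-\psi_2).
\]
Integrating backwards from $1/|a|$ shows that the difference at $x_0$ is
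$O(e^{-1/|a|})$. Convergence to the value for the cusp follows from the Volterra
equation.
\end{proof}

\section{Scattering spaces and outline}\label{global}

By a \emph{surface} we now mean a hyperbolic sphere with finitely many ends, each
a cusp, a cone point or a cap, at least one being a cusp. For cone angles less
than $\pi$, the surfaces of a given type form a connected family with
Fenchel--Nielsen coordinates. In a cap we place $\theta=0$ at the foot of a seam.
The holonomy of a pair of pants is analytic in the boundary traces
$2\cosh(\sqrt b/2)$. Choosing developing maps analytically, we can therefore
identify the complements of the ends with a fixed compact \emph{core}, on which
the metric is real analytic in all the coordinates, also across $b_e=0$ for each
end $e$.

We also use the space $\cC$ of marked spheres with given numbers of cusps and
cone points, the angles being arbitrary positive numbers. The edge lengths of
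geodesic triangulations, truncated in the cusps, make it a real analytic manifold
carrying an analytic family of metrics. It is connected, since there is exactly
one such metric for each conformal structure and each choice of angles allowed by
the Gauss--Bonnet formula \cite{He}. It contains the Fenchel--Nielsen family as
an open set. A cone point of angle $2\pi$ is simply a marked point. At a cone
point of arbitrary angle, the datum means the Cauchy data of the zero mode on a
small circle.

Select $n$ of the ends, including all the cusps, and call them \emph{ports}. A
\emph{solution} at energy $\mu$ satisfies $\Delta v=\mu v$ and the conditions at
all the ends, except that nothing is required of its zero modes at the ports. It
is \emph{hidden} if its data at all the ports vanish. Replacing the ends by the
boundary conditions of Lemma~\ref{dn} gives an elliptic problem on the core, of
index $n$. By Green's formula its cokernel is the space of hidden solutions, and
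the data of solutions are isotropic for the symplectic form
$\omega=\sum_edp_e\wedge dq_e$. So the data fill a Lagrangian subspace
\[
\Lambda(\mu)\subset(\bbR^2)^n,
\]
the \emph{scattering space}. It is analytic in the parameters wherever there is
no hidden solution. For $\mu>\frac14$ it is the graph $c_-=Sc_+$ of a symmetric
unitary matrix, where $c_\pm$ are the coefficients of $\beta(\pm\nu)u_\pm$.
Tangent vectors to the Lagrangian Grassmannian at $\Lambda$ are identified with
the symmetric forms $\omega(\dot u,u')$ on $\Lambda$.

Imposing further linear conditions on the data leaves the problem Fredholm. By
the usual Schur complement reduction, its kernel is locally identified with the
kernel of a finite matrix $M$. This matrix, and the data regarded as functionals
on its domain, are holomorphic in $\mu$, the core metric, the $b_e$ and the
$\psi$ of Lemma~\ref{dn}. Hence they are admissible in each $b_e$.

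A \emph{bound state} is a non-zero solution whose zero mode vanishes at every
cusp and every cone point, and satisfies the Neumann condition in every cap. If
there are no cone points, the bound states are exactly the cusp forms. The Theorem
will be proved by converting caps into cone points one at a time, showing at each
step that an unwanted bound state would survive. Proposition~\ref{transfer}
provides the step, Proposition~\ref{absolute} the final contradiction, and
Proposition~\ref{submersion} the parameters needed to retain the prescribed
forms.

\section{Bounds on eigenvalue branches}\label{bounds}

Let $\Delta_*$ be the pseudo-Laplacian \cite{LP,CdV1}, defined by the Dirichlet
form on functions whose zero modes vanish beyond a fixed horocycle in each cusp.
It has compact resolvent. In a bounded range of energies, the bound states are
the eigenfunctions of $\Delta_*$ which have zero integral over a thin annulus
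adjoining each horocycle and over a small disc about each cone point. Along an
analytic path of surfaces there is a basis of analytic eigenbranches
\cite[Ch.~VII]{Ka}. They satisfy $|\dot\mu|\le C\mu$, where $C$ depends only on
the supremum of $|\dot g|_g$. The following dichotomy is a version of that in
\cite[\S3]{HJ2}.

\begin{lemma}\label{dichotomy}
Consider an analytic family of surfaces of one type over a connected manifold,
and a finite set $E\subset\bbR$. Either almost every member has no bound state
with eigenvalue outside $E$, or there is a continuous function $\mu(t)$ which is
everywhere the eigenvalue of a bound state and lies outside $E$ on a dense set.
\end{lemma}

\begin{proof}
Locally, and below a spectral cutoff, $\Delta_*$ is an analytic symmetric matrix
$A(t)$ and the integrals above form an analytic map $f(t)$. The bound states span
$\bigcap_j\ker fA^j$. Call $t$ generic if, for arbitrarily large cutoffs, this
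space and its intersections with $\ker(A-\lambda)$, $\lambda\in E$, have constant
dimension near $t$. Almost every $t$ is generic.

Suppose that a generic point has a bound state with eigenvalue outside $E$. Along
any analytic path through this point, the eigenvalue lies on a branch of bound
states, at first nearby and then, by analyticity, along the whole path. At
another generic point the branch cannot take a value in $E$, since it would then
be constant. So the least such eigenvalue $\mu(t)$ is defined at all generic
points, and $\log\mu$ is locally Lipschitz on them. It extends continuously, and
a limit of normalized bound states is a bound state.
\end{proof}

Along an analytic path, a continuous choice of eigenvalue is piecewise an
analytic branch. Finite limits of branches under pinching were established by
Wolpert \cite{Wo} and Judge \cite{J3}. We give a direct proof of the bound needed
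here.

\begin{lemma}\label{bounded}
Consider an analytic path on which one cap has $b=\ell^2\to0$, while off that end
the metric has bounded $b$-derivative. Then any continuous choice $\mu(b)$ of
eigenvalue of $\Delta_*$ is bounded.
\end{lemma}

\begin{proof}
The area form of \eqref{model} is $dy\,d\theta$. So for a normalized eigenbranch
$v$, with integrals taken over the end,
\begin{equation}\label{hf}
\frac{d\mu}{db}=\int\Bigl(v_y^2-\frac{v_\theta^2}{h^2}\Bigr)+O(\mu),\qquad
\mu\ge\int\Bigl(hv_y^2+\frac{v_\theta^2}h\Bigr).
\end{equation}
Test the equation of a non-zero mode $u$ against $w^2u$, where $w=\chi h^{-1/2}$
and $\chi$ cuts off near $y_0$. Since $hw'^2\le C/h$, this gives
$\kappa^2\int\chi^2u^2/h^2\le(\mu+C)\int u^2/h$. Summing over the modes,
$d\mu/db\ge-C(1+\mu)^2$, so
\[
(1+\mu(b'))^{-1}\ge(1+\mu(b))^{-1}-Cb,\qquad b'<b.
\]
It therefore suffices to show that $b\mu\to0$.

Put $T=b\int v_\theta^2/h^2$. By \eqref{hf}, $T\le\mu$ and
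$d(b\mu)/db\ge\mu-T-Cb\mu$. So $e^{Cb}b\mu$ is non-decreasing and has a limit
$\kappa_*^2$ at $b=0$. Suppose that $\kappa_*>0$. We claim that then
$T\le CL(\mu-T)$. This gives $d\log(b\mu)/db\ge c/(bL)-C$, which is not
integrable at $0$, a contradiction.

With $y=\ell\tan s$, a mode satisfies $u''+Qu=0$, where
$Q=\mu\sec^2s-\kappa^2/b$. By \eqref{hf} the claim follows from
\begin{equation}\label{noncon}
\kappa^2\int u^2\cos^2s\,ds\le CL\int(bu'^2+\kappa^2u^2\sin^2s)\,ds ,
\end{equation}
a logarithmic non-concentration estimate of the kind found in \cite{CP}. Only a
neighborhood of $s=0$ needs attention.

If $\kappa>\kappa_*$ then, the frequencies being discrete, $Q\le-c\kappa^2/b$ on
a fixed interval $[0,s_0]$. Testing against $\chi^2u$, with $\chi$ supported
there and equal to $1$ near $0$, gives
$c\kappa^2\int\chi^2u^2\le b\int\chi'^2u^2$ and hence \eqref{noncon}.

If $\kappa\le\kappa_*$, monotonicity gives $Q\ge\mu\tan^2s-C$, and
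$\mu\asymp1/b$. Set $P=Q+\ell^{-1}\chi(s/\sqrt\ell)$, where now $\chi\ge0$ has
compact support and equals $1$ on $[0,1]$. For $0\le s\le1$,
\[
c(\ell+s^2)\le bP\le C,\qquad b|P'|\le C(\sqrt\ell+s),\qquad b|P''|\le C.
\]
The Liouville--Green energy $I=P^{1/2}u^2+P^{-1/2}(u'+P'u/4P)^2$ satisfies
\[
|I'|\le C\bigl((P-Q)P^{-1/2}+|P''|P^{-3/2}+P'^2P^{-5/2}\bigr)I,
\]
and the coefficient has bounded integral over $[0,1]$. So $I\asymp I(0)$ there.
It follows that $\int_0^1u^2\le C\ell L\,I(0)$, while
$\int_{1/2}^1(u^2+bu'^2)\ge c\ell\,I(0)$. This proves \eqref{noncon}.
\end{proof}

\section{Formal solutions at a short geodesic}\label{formal}

Let $X(t,b)$ be a family of surfaces with a distinguished end $e$, of parameter
$b$, and at least one other cusp. Suppose that off this end the metric is analytic
in $t$ and admissible in $b$. Let $W(\mu,t)$ be the space of solutions on $X(t,0)$
which satisfy the conditions for a bound state at all ends other than $e$.

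\begin{proposition}\label{transfer}
Fix $C>0$ and a finite set $E\subset(\frac14,\infty)$. Every non-empty open set
of parameters contains another, in which almost every $t_*$ has the following
properties.

There are finitely many analytic germs $\rho_j(t)>0$ at $t_*$, with
$W(\frac14+\rho_j(t)^2,t)\ne0$, and there are complex numbers $c_j$. Each partial
derivative of $\rho_j$ either vanishes identically or is non-zero at $t_*$.
Suppose that $t_N\to t_*$, $\ell_N\to0$, and that $X(t_N,\ell_N^2)$ has a bound
state with eigenvalue $\mu_N\to\mu_\infty\le C$. Then one of the following holds.
\begin{enumerate}
\item For some $j$, $\mu_\infty=\frac14+\rho_j(t_*)^2$ and
$\exp(2i\rho_j(t_N)L_N)\to c_j$ along a subsequence.
\item For all $(t,a)$ near $(t_*,0)$ with $a>0$, the surface $X(t,-a^2)$ has a
bound state, with eigenvalue tending to $\mu_\infty$ as $(t,a)\to(t_*,0)$.
\end{enumerate}
Moreover, if $\mu_\infty\in E$ then $\mu_N-\mu_\infty=O(\ell_N^\delta)$ along a
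subsequence, for some $\delta>0$.
\end{proposition}

\begin{proof}
First, $W(0,t)=0$. Indeed a harmonic function in this space has no flux at $e$,
so its zero mode there is constant. By Green's formula it is constant, and it
vanishes because of the other cusp. Hence the $\mu_N$ stay away from $0$. Also,
by analytic Fredholm theory, for a given $t_0$ we have $W(\mu,t_0)\ne0$ for only
finitely many $\mu\in[0,C]$.

Near each of these energies, and for $t$ near $t_0$, reduce the problem with no
condition on the datum at $e$ to a matrix $M(\mu,t,b)$. Some maximal minor of
$M(\mu,t_0,0)$ is not identically zero in $\mu$. Let $P$ be the Weierstrass
polynomial of this minor of $M$. Only the roots of $P$ matter, so we replace the
entries of $M$, and of the datum $(p,q)$ at $e$, by their remainders modulo $P$.
We now have polynomials in $\mu$. Their coefficients are given by contour
integrals and so are admissible.

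The coefficients in the $b$-expansions of all these functions, with their
$t$-derivatives and complex conjugates, generate over $\bbQ(E)$ a countable ring
of analytic functions on a connected neighborhood of $t_0$. Take $t_*$ to be a
point at which no non-zero element of this ring vanishes. An irreducible
polynomial over its field of fractions then has non-zero discriminant at $t_*$,
so its roots are analytic germs. Thus the algebraic closure $F$ is a field of
germs at $t_*$, stable under differentiation and conjugation. As $F$ is a field,
\begin{equation}\label{unit}
f\in F,\ f(t_*)=0\quad\Longrightarrow\quad f=0.
\end{equation}

The polynomial $P$ splits over the field $\cP$ of Puiseux series in $b$ with
coefficients in $F$. Consider the roots $\tilde\mu$ at which $M(\tilde\mu)$ has a
kernel and whose constant term takes a real value greater than $\frac14$ at
$t_*$. This term is real by \eqref{unit}, and we write it as
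$\frac14+\rho_j(t)^2$. The stated properties of the $\rho_j$ follow by setting
$b=0$ and from \eqref{unit}.

Given the sequence, fix a non-principal ultrafilter. Let $\bbK$ be Robinson's
field \cite{LR} of sequences which, along the ultrafilter, are bounded by some
power of $1/\ell_N$, modulo those smaller than every power of $\ell_N$.
Asymptotic summation at $(t_N,\ell_N^2)$ is a ring homomorphism $\cP\to\bbK$, and
hence an embedding. It takes the expansion of an admissible function to the
sequence of values of $f^{\rm cap}$. Note that $L\notin\cP$, since a non-zero
element of $\cP$ is asymptotic to a constant times a power of $b$.

The class of $(\mu_N)$ is a root of $P$, so it is one of the Puiseux roots
$\tilde\mu$. If $\mu_\infty\in E$, its constant term is $\mu_\infty$ by
\eqref{unit}, which proves the last assertion. The normalized bound states define
a non-zero element of the kernel of $M(\tilde\mu)$ over $\bbK$.

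Suppose that the datum of this element vanishes. Then all maximal minors of the
matrix obtained by adjoining the rows $p,q$ to $M$ vanish at $\tilde\mu$. For a
linear combination $G$ of these minors, let $\Pi_G(t,b)$ be the product of its
values at the roots of $P$ near $\mu_\infty$. This is admissible and has zero
expansion, on a neighborhood of $t_*$ independent of $G$. By Lemma~\ref{watson},
$\Pi_G^{\rm cone}=0$. A vector space is not a finite union of proper subspaces,
so for each $(t,a)$ one of these roots annihilates every $G$. This gives a bound
state, whose eigenvalue is real by self-adjointness, and (2) holds.

Suppose instead that the datum is non-zero. Green's formula holds up to
negligible errors for elements of the kernel over $\bbK$, so their data span a
single line. Since the matrices have entries in $\cP$, this line is spanned by
some $(p,q)\in\cP^2$ depending only on $\tilde\mu$. Let $\nu\in\cP$ be a square
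root of $\frac14-\tilde\mu$. If $\nu=0$ then \eqref{cap} reads $p=qL$, which is
impossible. So $\nu\ne0$ and
\begin{equation}\label{match}
e^{2\nu L}=\frac{q+\nu p}{q-\nu p}=c\,b^{-\gamma}(1+\eta),
\end{equation}
where $0\ne c\in F$, $\gamma\in\bbQ$ and $\eta\in\cP$ has positive order. If
$\mu_\infty>\frac14$, take $\nu=i\rho_j+\cdots$. The left side has modulus one,
so $\gamma=0$ and (1) holds with $c_j=c(t_*)$.

It remains to exclude $0<\mu_\infty\le\frac14$. Choose the sign of $\nu$ so that
its limit lies in $[0,\frac12)$. By \eqref{match} this limit is $\gamma$, so
$\nu-\gamma$ has positive order by \eqref{unit}. Then
$e^{2(\nu-\gamma)L}\to1$, so $c=1$ and $2(\nu-\gamma)L=\log(1+\eta)\in\cP$. As
$L\notin\cP$ we must have $\nu=\gamma$. But then $\tilde\mu$ is a constant, so
$(p,q)$ may be taken to have entries in $F((b))$. Now \eqref{match} forces
$\gamma\in\bbZ$, whereas $0<\gamma<\frac12$.
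\end{proof}

We use two theorems of Hillairet and Judge on the triangles
$T_\tau=\{z:0<\operatorname{Re}z<\tau,\ |z|>1\}$ in the upper half-plane. For all
but countably many $\tau\in(0,1)$, the Neumann Laplacian of $T_\tau$ has no
non-constant $L^2$ eigenfunction \cite[Theorem 1.1]{HJ2}. For all but countably
many $\alpha$, the hyperbolic triangle with angles $0,\alpha,\alpha$ has simple
Dirichlet spectrum \cite{HJ1}. By odd reflection the same is then true of
$T_\tau$, with $\tau=\cos\alpha$.

\begin{proposition}\label{absolute}
In a Fenchel--Nielsen family of surfaces with exactly one cusp and at least three
other ends, almost every member has no bound state.
\end{proposition}

\begin{proof}
We use induction on the number of caps. If there are none and the statement
fails, then by Lemma~\ref{dichotomy} every member of $\cC$ has a bound state. Take
the double of a triangle $T_\tau$ to which both theorems apply. Let the remaining
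cone points be marked points, one of which lies in $T_\tau$ off the nodal sets of
all the Dirichlet eigenfunctions. The even part of a bound state vanishes by the
first theorem. The odd part is a Dirichlet eigenfunction vanishing at the marked
point, so it vanishes too. This is a contradiction.

If there is a cap, let $b$ be its parameter and $t$ the other coordinates.
Suppose that the statement fails, and take $\mu(t,b)$ from Lemma~\ref{dichotomy}.
By Lemma~\ref{bounded} and the bound $|\dot\mu|\le C\mu$, it is bounded as
$b\to0$, locally uniformly in $t$. Apply Proposition~\ref{transfer} with
$t_N=t_*$, choosing $L_N\to\infty$ so that each $\exp(2i\rho_j(t_*)L_N)$ stays
away from $c_j$. Then (2) gives bound states on an open set of surfaces with one
cap fewer, contrary to the inductive hypothesis.
\end{proof}

\section{Variation of the scattering spaces}\label{variation}

In this section the ports are the cusps. It is essential that the number of caps
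required does not depend on the energies.

\begin{lemma}\label{dense}
Let $n\ge3$ and $J=1+n+n(n+1)/2$. Fix $\mu>\frac14$ and a proper algebraic subset
of the Lagrangian Grassmannian. Almost every surface with $n$ cusps and $J$ caps
has no hidden solution at energy $\mu$, and has $\Lambda(\mu)$ outside this
subset.
\end{lemma}

\begin{proof}
Allow each of the $J$ ends to be a cap or a cone point, and require the datum
there to lie in an arbitrary real line. The problem still has index $n$.
Adjoining $n$ of the $2n$ rows of cusp data to its matrix, and taking
determinants, gives a vector $\Omega$. This vanishes if there is a hidden
solution, and is otherwise the Pl\"ucker vector of $\Lambda(\mu)$. Let $G$ be a
homogeneous polynomial of positive degree which vanishes on the subset but not on
the Grassmannian. If the Lemma fails then $G(\Omega)=0$ on all the capped
surfaces, by analyticity.

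When the caps are short, $G(\Omega)$ is a homogeneous polynomial in the vector
spanning the first line, with coefficients admissible in $b_1$. It vanishes when
this vector is $n_r(rL_1)$. The first non-zero term of its expansion would thus
give a non-zero trigonometric polynomial tending to zero as $L_1\to\infty$. So the
expansion vanishes. By Lemma~\ref{watson}, $G(\Omega)=0$ when the first end is a
cone point, for every line. Repeating this at each end and continuing
analytically, we find that $G(\Omega)=0$ on all of $\cC$, for all lines.

To contradict this, take the first line to be that of the regular solution. Choose
the first angle so that $\mu$ is not an $L^2$ eigenvalue of the surface with this
one cone point. This excludes only countably many angles. Indeed, in a fixed
conformal class the metric is analytic in the angle \cite{J1,J2}. Its variation is
$2\dot\varphi g$, where $\dot\varphi$ is a non-zero multiple of the Green
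function of $\Delta+2$. So a branch of cusp forms has
$\dot\mu=-2\mu\int\dot\varphi v^2\ne0$.

Let the other cone points $o_j$ have angle $2\pi$. Near $o_j$ a solution is the
sum of an analytic function and $\alpha_j(v)R\log\varrho$, where $\varrho$ is the
distance to $o_j$ and $R$ is the regular radial solution. We require $\alpha_j(v)$
to be $\tau_j$ times the value at $o_j$ of the analytic part; these are the point
interactions of \cite{CdV1}. For small $\tau_j$ there is no hidden solution.
Choose $o_1,\dots,o_n$ so that evaluation there is injective on the solutions
with $\tau=0$, and take $\tau_1,\dots,\tau_n$ small and non-zero. Then
$\alpha_1,\dots,\alpha_n$ are coordinates on the space of solutions. Let
$v_1,\dots,v_n$ be the dual basis.

Suppose that $\sum c_{jl}v_jv_l=0$ with $c$ symmetric. The functions
$1,\log\varrho,\log^2\varrho$ are independent over the analytic germs at $o_j$.
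The coefficient of $\log^2\varrho$ gives $c_{jj}=0$. That of $\log\varrho$ then
gives $\sum_lc_{jl}v_l=0$ near $o_j$, and hence everywhere. So $c=0$. Thus the
forms $v\mapsto v(o)^2$ span all quadratic forms on the solutions, and we choose
the last $n(n+1)/2$ points to give a basis. By Green's formula the derivative of
$\Lambda(\mu)$ in $\tau_j$, at $\tau_j=0$, is a non-zero multiple of $v(o_j)^2$.
So $\Lambda(\mu)$ fills an open set, on which $G$ cannot vanish identically.
\end{proof}

\begin{proposition}\label{submersion}
Given $n\ge3$ and $k$ there is $J$ with the following property. For any distinct
$\mu_0,\dots,\mu_k>\frac14$, almost every surface with $n$ cusps and $J$ caps has
no hidden solution at these energies, and is a point at which
$(\Lambda(\mu_0),\dots,\Lambda(\mu_k))$ is a submersion.
\end{proposition}

\begin{proof}
By analyticity one such surface suffices. Write $\mu_j=\frac14+r_j^2$ with
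$r_0>\dots>r_k>0$. Let $I$ be the set of $n$ cusps, and add a set
$H=H_0\sqcup\dots\sqcup H_k$ of further cusps with $|H_j|=n(n+1)/2$.
Lemma~\ref{dense} gives a surface with cusps $I\cup H$ which has, for each $j$, no
hidden solution at $\mu_j$ and the following property. If $s_e$ are the columns of
the block $S_{IH}$ of $S(\mu_j)$, then the $s_es_e^{\mathsf T}$, $e\in H_j$, form a
basis of the complex symmetric matrices.

Replace the cusps in $H$ by short caps. By \eqref{cap} the new scattering matrix
at $\mu_j$ is, up to errors which are $O(b)$ together with their $L$-derivatives,
\[
S_j'=S_{II}+S_{IH}Z(1-S_{HH}Z)^{-1}S_{HI},\qquad
Z=\operatorname{diag}(-e^{2ir_jL_e}),
\]
provided the inverse is bounded. In that case there are also no hidden solutions.

The Jacobian of $(S_0',\dots,S_k')$ with respect to $(L_e)_{e\in H}$ is
meromorphic in the $L_e$. Put $L_e=i(l+1)T$ for $e\in H_l$ and let $T\to\infty$.
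Then
\[
\partial_{L_e}S_j'=-2ir_je^{2ir_jL_e}\bigl(s_es_e^{\mathsf T}+o(1)\bigr).
\]
By the rearrangement inequality, the terms of the determinant which pair $S_j'$
with $H_j$ for every $j$ dominate, and their sum is non-zero. So the Jacobian is
non-zero at some real point at which all the inverses exist. The phases at this
point recur approximately for arbitrarily large real $L_e$, where the errors are
negligible.
\end{proof}

\section{Prescription of the cusp forms}\label{prescribe}

Put $E=\{\lambda_1,\dots,\lambda_k\}$, $\lambda_i=\frac14+r_i^2$, $d=\sum d_i$ and
$n_0=\sum d_i(d_i+3)/2$. The ports will be indexed by $\{0\}\cup A\cup B$, where
\[
|B|=n_0+1,\qquad A=A_1\sqcup\dots\sqcup A_d,\qquad
|A_j|=d+1+|B|+\sum_{l>j}|A_l| .
\]
The port $0$ is always a cusp. In addition there are the $J$ caps of
Proposition~\ref{submersion}, which are not ports. Let $m$ denote all the
Fenchel--Nielsen coordinates other than $b=(b_e)_{e\in A\cup B}$.

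At $b=0$ choose a value of $m$ at which there are no hidden solutions at the
energies $\lambda_i$, and at which $\Lambda=(\Lambda(\lambda_i))_i$ is a
submersion. Call the value of this map $\Lambda^0$, and complete $\Lambda$ to
local coordinates $(\Lambda,m')$. The implicit function theorem gives
\begin{equation}\label{ift}
m=m(\Lambda,m',b),
\end{equation}
analytic in $(\Lambda,m')$ and admissible in each $b_e$, for which the scattering
space at $\lambda_i$ is exactly $\Lambda_i$. This holds for all small $b$, whether
the ports are caps, cusps or cone points. So at the energies $\lambda_i$ the
problem becomes one of linear algebra.

List the $\lambda_i$ with multiplicity. We choose successively, for
$j=1,\dots,d$, a vector $u_j$ in the corresponding space $\Lambda_i^0$ and lengths
for the ports in $A_j$. We require that $u_j$ vanish at $0$, at $B$ and at $A_l$
for $l>j$, and that it satisfy \eqref{cap} at $A_l$ for $l<j$. These conditions
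leave a space of dimension at least $|A_j|-1-|B|-\sum_{l>j}|A_l|=d$. So $u_j$ can
be taken independent of the earlier vectors of the same energy. Then choose large
numbers $L_e^0$, $e\in A_j$, so that $u_j$ satisfies \eqref{cap} there too. At the
end each $\Lambda_i^0$ has a subspace of dimension $d_i$ whose elements vanish at
$0$ and $B$ and satisfy \eqref{cap} throughout $A$.

We now deform this configuration. Let $\bbT\subset(\bbR/2\pi\bbZ)^k$ be the
closure of the line $\phi(L)=(r_1L,\dots,r_kL)$. It is a torus. Given
$\phi_e\in\bbT$ and linear forms $z_{i,e}$ on $\bbR^{d_i}$, for $e\in A\cup B$,
set
\[
\cL_i=0\oplus\bigoplus_e\bbR\,n_{r_i}(\phi_{e,i}),\qquad
U_i=\Bigl\{0\oplus\bigoplus_ez_{i,e}(x)\,n_{r_i}(\phi_{e,i}):x\in\bbR^{d_i}\Bigr\}.
\]
For $e\in A$ we always take $\phi_e=\phi(L_e)$. The subspaces just constructed
are of this form, with $L_A=L_A^0$ and $z=z^0$, where $z^0_{i,e}=0$ for $e\in B$.
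So for $(L_A,z)$ near $(L_A^0,z^0)$ the isotropic spaces $U_i$ are close to them,
whatever the phases at $B$. The Lagrangians near $\Lambda_i^0$ which contain $U_i$
can be written as $\Lambda_i(U_i,\sigma_i)$, with $\sigma_i$ in a ball. Let $\cZ$
be the space of parameters
\[
(L_A,z,\sigma,m',\phi_B),
\]
the product of a small ball with $\bbT^B$. The next lemma says that, when the
phases at $B$ are free, nothing remains of the constraints.

\begin{lemma}\label{dominant}
Fix $e_0\in B$ and any value of $\phi_{e_0}$. For almost all values of the other
parameters, the map from this slice of $\cZ$ to $(\Lambda,L_A,m')$ is a
submersion. Also, for any phases, $\Lambda_i\cap\cL_i=U_i$ for almost all
$(z,\sigma)$.
\end{lemma}

\begin{proof}
Fix the phases. The $\omega$-orthogonal $\cL_i^\perp$ is obtained from $\cL_i$ by
freeing the datum at $0$. Let $Y_i=\Lambda_i\cap\cL_i^\perp$, and for
$u\in\cL_i^\perp$ let $\alpha_{i,e}(u)$ be the coefficient of
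$n_{r_i}(\phi_{e,i})$. For any $\xi\in\cL_i^\perp\setminus\cL_i$ there is a
Lagrangian containing $U_i+\bbR\xi$ and meeting the Lagrangian $\cL_i+\bbR\xi$ in
nothing more. For this choice of $\Lambda_i$ we have $Y_i=U_i+\bbR\xi$ and
$\Lambda_i\cap\cL_i=U_i$. The pairs $(z,\Lambda)$ with $U_i\subset\Lambda_i$ and
$\dim U_i=d_i$ form an irreducible variety, so generically
$\Lambda_i\cap\cL_i=U_i$ and $\dim Y_i=d_i+1$.

Regard variations of $\Lambda_i$ as symmetric forms. Varying $\sigma_i$ gives all
forms vanishing on $U_i\times\Lambda_i$. Varying $z$ gives the restrictions
$\omega(\dot u,u')$ to $U_i\times\Lambda_i$, where $u\mapsto\dot u$ is an
arbitrary linear map from $U_i$ to $\cL_i$. These are all the bilinear forms
vanishing on $U_i\times Y_i$. There remain the restrictions to $U_i\times Y_i$.
For all $i$ together they form a space of dimension $n_0$.

Moving $\phi_e$ in the direction $(r_1,\dots,r_k)$ gives in this space, up to a
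non-zero factor in each component, the vector $(\alpha_{i,e}\otimes\alpha_{i,e})_i$.
The restrictions of the $\alpha_{i,e}$, $e\in B$, to $Y_i$ can be prescribed
arbitrarily by the choice of $z$ and $\xi$. So the $n_0$ vectors with $e\ne e_0$
form a basis at some point of the variety, and hence generically.
\end{proof}

For $R\subset B$ define a family $\cF_R$ of surfaces by \eqref{ift}, with
parameters in $\cZ$, as follows. The ports in $A$ are caps. A port $e\in R$ is a
cone point of small angle $a_e$, and its phase $\phi_e$ is free. A port
$e\in B\setminus R$ is a cap of small length $\ell_e$, with $\phi_e=\phi(L_e)$.
Each $\cF_R$ is a connected analytic family. The solutions whose data lie in $U_i$
and vanish at $R$ form a space $U_i^R$ of bound states with eigenvalue
$\lambda_i$.

For $e\in B\setminus R$ let $t'$ denote the parameters of $\cF_R$ other than
$\ell_e$, and put $t=(t',\phi_e)$. Treating $\phi_e$ and $b_e$ as independent
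gives a family $X(t,b_e)$ as in \S\ref{formal}. It contains $\cF_R$, where
$b_e=\ell_e^2$ and $\phi_e=\phi(L_e)$. It also contains $\cF_{R\cup\{e\}}$, where
$b_e<0$.

\begin{lemma}\label{moving}
Fix $\phi_e$ and $\mu>\frac14$. For almost every $t'$ we have $W(\mu,t)=U_i^R$ if
$\mu=\lambda_i$, and $W(\mu,t)=0$ if $\mu\notin E$.
\end{lemma}

\begin{proof}
The data of an element of $W(\lambda_i,t)$ are $\omega$-orthogonal to $U_i$. If
$z_{i,e}\ne0$, this forces the datum at $e$ to be a multiple of
$n_{r_i}(\phi_{e,i})$. So the data lie in $\Lambda_i\cap\cL_i$, and
Lemma~\ref{dominant} applies.

For $\mu\notin E$ it suffices, by analyticity, to find one $t'$ with
$W(\mu,t)=0$. Let all the ports in $B$ be cusps. For almost every $(m,L_A)$ there
is then no hidden solution at $\mu$, and $(\Lambda,\Lambda(\mu))$ is a submersion
in $m$. This follows from Proposition~\ref{submersion}, by continuity at $b_A=0$
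and analyticity. By Lemma~\ref{dominant}, some point of $\cZ$ with the given
$\phi_e$ lies over such a pair $(m,L_A)$.

For $e'\in B\setminus R$, $e'\ne e$, choose a sequence $L_{e'}\to\infty$ along
which $\phi(L_{e'})$ tends to the phase $\phi_{e'}$ of this point and the lines
\eqref{cap} at energy $\mu$ converge. Let the cone angles tend to zero. The
limiting conditions confine the data to a subspace which is $0$ at the port $0$,
$\bbR^2$ at $e$, and at most a line at each other port. A generic Lagrangian meets
this subspace trivially. For an example take the sum of complementary lines and a
graph joining the ports $0$ and $e$. Varying $m'$ moves $\Lambda(\mu)$ over an
open set without changing the subspace, so we can arrange that the intersection is
trivial. Then $W(\mu,t)=0$ far enough along the sequence.
\end{proof}

\begin{proposition}\label{relative}
For every $R\subset B$, almost every member of $\cF_R$ has no bound state with
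eigenvalue outside $E$.
\end{proposition}

\begin{proof}
By Lemma~\ref{dominant}, the map from $\cF_B$ to the Fenchel--Nielsen coordinates
$(m,L_A,a_B)$ is almost everywhere a submersion. So the case $R=B$ follows from
Proposition~\ref{absolute}. Proceeding downwards, suppose that the statement holds
for $R\cup\{e\}$ but fails for $R$. Let $\mu(t',\ell_e)$ be the function given by
Lemma~\ref{dichotomy}.

At a value of $t'$ with $z_{i,e}=0$ for all $i$, the spaces $U_i$ and $\Lambda_i$
do not depend on $\phi_e$. So $m$ has bounded derivative in $b_e$, and
Lemma~\ref{bounded} shows that $\mu$ is bounded as $\ell_e\to0$. The derivatives
of the metric in $t'$ are bounded uniformly in $\ell_e$ and $\phi_e$. Hence
$\mu\le C$ for all $t'$ in an open set and all small $\ell_e$.

Apply Proposition~\ref{transfer} over this set. We may take $t_*=(t_*',\phi_*)$
such that $W(\lambda_i,t_*)=U_i^R$ and $\dim U_i^R$ is constant near $t_*$, for
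each $i$. Consider those $j$ with $\frac14+\rho_j(t_*)^2\notin E$. By
Lemma~\ref{moving}, $\rho_j(\,\cdot\,,\phi_*)$ is not constant, so its gradient at
$t_*'$ is non-zero. Choose a direction $\xi$ in which all these functions have
non-zero derivative, and choose $L_N\to\infty$ with $\phi(L_N)\to\phi_*$. Put
\[
t_N=(t_*'+\tau_N\xi/L_N,\ \phi(L_N)),\qquad0\le\tau_N\le1.
\]
The derivative of $\rho_j(t_N)L_N$ with respect to $\tau_N$ tends uniformly to a
non-zero constant. So $\tau_N$ can be chosen to keep each
$\exp(2i\rho_j(t_N)L_N)$ at least a fixed distance from $c_j$. The surfaces
$X(t_N,\ell_N^2)$ belong to $\cF_R$. After arbitrarily small perturbations within
$\cF_R$, they have bound states $v_N$ with eigenvalues $\mu_N\notin E$, and we may
assume that $\mu_N\to\mu_\infty\le C$.

If $\mu_\infty\notin E$, alternative (1) of Proposition~\ref{transfer} has been
excluded. Alternative (2) gives bound states with eigenvalues outside $E$ on an
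open subset of $\cF_{R\cup\{e\}}$, contrary to hypothesis.

If $\mu_\infty=\lambda_i$, then $\mu_N-\lambda_i=O(\ell_N^\delta)$ along a
subsequence. Normalize $v_N$ on the core. Consider the problem at energy
$\lambda_i$ with no condition on the datum at $e$. Its kernel is $U_i^R$ at
$(t_*,0)$ and contains $U_i^R$ nearby, so the problem is uniformly injective
modulo $U_i^R$. Thus there are $u_N\in U_i^R$ with $v_N-u_N=O(\ell_N^\delta)$ on
the core.

The same bound holds in $L^2$ on the other ends and, by the Volterra equation, for
the non-zero modes in the cap $e$. For the zero mode in this cap put
$y=\ell\sinh\varrho$ and multiply by $(\cosh\varrho)^{1/2}$. The equation becomes
\[
w''+\bigl(\mu-\tfrac14-\tfrac14\operatorname{sech}^2\varrho\bigr)w=0
\]
on an interval of length $L_N+O(1)$, and its propagator is uniformly bounded.
Hence $\|v_N-u_N\|_{L^2}=O(\ell_N^\delta L_N^2)$, which tends to zero. But
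$\mu_N\ne\lambda_i$, so $v_N$ is orthogonal to $u_N$, and its norm is bounded
below. This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of the Theorem]
A member of $\cF_\emptyset$ has one cusp, and all its other ends are caps. So its
bound states are its cusp forms. By Proposition~\ref{relative}, almost every
member has no cusp form with eigenvalue outside $E$. There are no hidden solutions
at $\lambda_i$, so the cusp forms with this eigenvalue correspond to
$\Lambda_i\cap\cL_i$. By Lemma~\ref{dominant} this is almost always $U_i$, which
has dimension $d_i$. If the caps are formed by $\theta\sim-\theta$, the surface is
a complete hyperbolic orbifold of genus zero with elliptic points of order two,
and so is the quotient of the upper half-plane by a cofinite Fuchsian group. If
they are formed by $\theta\sim\theta+\frac12$, it is a smooth non-orientable
surface.
\end{proof}

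\end{document}
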